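# Convex cocompactness in surface bundle groups: reducible monodromy and the Kent–Leininger representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ryang proved that finitely generated, purely pseudo-Anosov subgroups of a surface bundle group with abelian monodromy are convex cocompact. We prove this for every monodromy group that does not contain two independent pseudo-Anosov elements, including full multicurve stabilizers. We also prove it for the Kent–Leininger representation of the figure-eight knot group, which pushes two points instead of one. Consequently there are convex cocompact closed surface subgroups of mapping class groups, and closed surface bundles over surfaces with word hyperbolic fundamental group.

## 1. Introduction

A subgroup of a mapping class group is *convex cocompact* if it has a quasiconvex orbit in Teichmüller space [FM]. Such a group is finitely generated and *purely pseudo-Anosov*: its infinite-order elements are pseudo-Anosov. Farb and Mosher asked whether the converse holds. Following Ryang, we say that a group of mapping classes has the *converse property* if all its finitely generated, purely pseudo-Anosov subgroups are convex cocompact. Both convex cocompactness and the converse property are unchanged by passing to finite-index subgroups or overgroups.

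Let $S$ be a connected orientable finite-type surface with $\chi(S)<0$. Put $S^z=S\setminus\{z\}$ and $\pi=\pi_1(S,z)$. The Birman sequence is
$$1\to\pi\to \mathrm{Mod}(S^z,z)\xrightarrow{\ \Phi\ }\mathrm{Mod}(S)\to1 .$$
For $H<\mathrm{Mod}(S)$, the group $\Gamma_H=\Phi^{-1}(H)$ is the image of the fundamental group of any $S$-bundle with monodromy group $H$.

### Previous results

The converse property for $\Gamma_H$ was proved:

- for finite $H$, by Kent–Leininger–Schleimer [KLS];
- for $H$ generated by a pseudo-Anosov element, by Dowdall–Kent–Leininger [DKL];
- for all cyclic $H$, by Leininger–Russell [LR];
- for abelian, and hence solvable, $H$, by Ryang [Ry].

All these monodromy groups are virtually abelian.

Kent and Leininger [KL] found a different embedding of a bundle group. The figure-eight knot group $\Gamma_8$ is the fundamental group of the punctured torus bundle with monodromy $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Pushing two points $x$ and $Lx$ simultaneously gives an embedding $\Delta:\Gamma_8\to\mathrm{Mod}(S_{1,3})$, where $S_{1,3}$ is the thrice-punctured torus.

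They proved that **$\Delta(g)$ is pseudo-Anosov if and only if $g$ is a hyperbolic isometry of $\mathbb H^3$**, and so obtained the first purely pseudo-Anosov closed surface groups. They conjectured that these groups are convex cocompact. This conjecture and the existence of a hyperbolic surface-by-surface group are both recorded as open in the recent paper [DDLRS].

### New results

**Theorem A.** *Let $H<\mathrm{Mod}(S)$ be any subgroup that does not contain two independent pseudo-Anosov elements, for example the full stabilizer of a multicurve. A subgroup of $\Gamma_H$ is convex cocompact if and only if it is finitely generated and purely pseudo-Anosov.*

This contains Ryang's theorem and applies to bundles over arbitrary bases. The group $H$ may be infinitely generated, and it may contain mapping class groups of subsurfaces.

**Theorem B.** *A subgroup of $\Delta(\Gamma_8)$ is convex cocompact if and only if it is finitely generated and purely pseudo-Anosov.*

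**Corollary C.** *The mapping class groups of $S_{1,3}$ and of every closed surface of genus at least $4$ contain convex cocompact subgroups isomorphic to fundamental groups of closed hyperbolic surfaces. For every fiber genus at least $4$, there is a closed surface bundle over a hyperbolic surface with word hyperbolic fundamental group.*

Theorem B proves the Kent–Leininger conjecture, and Corollary C answers [FM, Questions 1.7 and 1.9]. We do not decide the converse property for $\Gamma_H$ when $H$ contains independent pseudo-Anosov elements.

### Method

We use the following theorem of Bestvina–Bromberg–Kent–Leininger.

**Theorem 1.1** [BBKL]. *A subgroup of a mapping class group is convex cocompact if and only if it is finitely generated, undistorted, and purely pseudo-Anosov.*

Write $|f|$ for word length in the mapping class group. Fix a hyperbolic metric and a curve $c$. Each generator changes lengths of curves by a bounded factor, so
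$$\operatorname{length}(fc)\le C^{|f|+1},\qquad i(c,fc)\le C^{|f|+1}.\tag{1}$$
To prove that a subgroup is undistorted, it therefore suffices to show that it stretches one curve exponentially. In both theorems we do this by counting the places where the curve doubles back around a marked point.

Curves are essential simple closed curves. The letter $C$ denotes a constant that may change from line to line.

## 2. Proof of Theorem A

By the classification of subgroups [Iv], $H$ is finite, is virtually cyclic, or preserves a multicurve. The first two cases are covered by [KLS, DKL, LR]. Assume the third, and let $G<\Gamma_H$ be finitely generated and purely pseudo-Anosov. After passing to finite index, $G$ and $\Phi(G)$ are torsion-free and $\Phi(G)$ fixes a curve $\alpha$.

### 2.1. The tree

Fix a finite-area hyperbolic metric on $S$ and a lift $\tilde z\in\mathbb H^2$ of $z$. Taking lifts that fix $\tilde z$ gives an action of $\mathrm{Mod}(S^z,z)$ on $\partial\mathbb H^2$ extending the deck action of $\pi$. Thus $\pi$ and $G$ act on the tree $T$ dual to the lifts of $\alpha$.

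Let $a\subset S^z$ be a curve isotopic to $\alpha$ in $S$. Its lifts are labelled by the edges of $T$, and their complementary regions by the vertices. Assign to $a$ the label of the region containing $\tilde z$. By [KLS], this is an equivariant bijection from the isotopy classes in $S^z$ of such curves to the vertices of $T$. Distinct classes are disjoint exactly when their vertices are adjacent. Write $\alpha_t$ for the class corresponding to $t$.

As in [LR], $G$ acts freely on $T$, since an element fixing $t$ fixes $\alpha_t$. Since $G$ is finitely generated, it preserves a subtree $T_G$ with finite quotient. The orbit map $G\to T_G$ is a quasi-isometry.

A *segment* is an oriented geodesic edge path in $T$ of length at least $2$. Its first and last edges cut off two closed intervals of $\partial\mathbb H^2$, on the sides facing away from the segment. Two segments *cross* if their four intervals are disjoint and alternate around the circle. A segment or line is *simple* if none of its subsegments crosses a $\pi$-translate of one of its subsegments.

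We use three consequences of the definition.

- The group $G$ preserves simplicity, because it normalizes $\pi$.
- The ends of a simple line determine a geodesic of $\mathbb H^2$ with simple image in $S$. Indeed, linked pairs of endpoints would give crossing long subsegments.
- Suppose a subarc of a lift of a simple closed curve crosses exactly the lifts of $a$ labelled by a segment, once each and in order. Then that segment is simple, since a crossing would force a self-intersection of the curve.

### 2.2. Long segments are not simple

**Lemma 2.1.** *There is $n_0\ge2$ such that no segment of length $n_0$ in $T_G$ is simple.*

*Proof.* Suppose otherwise. Since $T_G$ is locally finite and cocompact, it contains a simple oriented line $l$. Let $P(l)$ be the set of $\pi$-orbits of its subsegments of length $3$.

*Step 1: $P(l)$ is finite.* The associated simple geodesic meets $S\setminus\alpha$ in disjoint essential arcs, which fall into finitely many isotopy classes. So the subsegments of length $2$ fall into finitely many $\pi$-orbits.

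Fix the orbits of the initial and terminal length-$2$ subsegments of a length-$3$ segment. That segment is then a translate of $(\tau^ie',e,\tau^je'')$, where $e',e,e''$ are fixed and $\tau$ generates $\mathrm{Stab}_\pi(e)$. Its orbit is determined by $i-j$. If two values of $i-j$ differ by at least $2$, suitable translates cross. So at most two values occur in $l$.

*Step 2: $l$ is carried by a finitely generated subgroup of $G_0=G\cap\pi$.* Choose $l$ to minimize $|P(l)|$. There is $n$ such that every subsegment of $l$ of length $n$ contains representatives of all of $P(l)$. Otherwise, a limit of $G$-translates of longer and longer subsegments omitting an orbit would contradict minimality. Call the subsegments of length $n$ *windows*.

If $g\in G$ carries a window to a window, then $g$ permutes $P(l)$. We claim that $g\in\pi$ when this permutation is trivial.

In that case $g$ agrees with some element of $\pi$ on each length-$3$ subsegment of $l$. Segments of length $2$ have trivial stabilizer in $\pi$, so these elements coincide. Thus $g$ agrees on all of $l$ with a single $u\in\pi$. For the same reason, $g$ agrees with a single element of $\pi$ on $ul$. The lines $l$ and $ul=gl$ share a window, so this element is again $u$.

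Hence $gu$ and $ug$ agree on $l$. The commutator of $g$ and $u$ lies in $\pi$, so it is trivial. If $g\ne1$, then $u\neq1$, because $G$ acts freely. Centralizers of pseudo-Anosov elements are virtually cyclic, so a nonzero power of $g$ lies in $\langle u\rangle$. Since $\Phi(G)$ is torsion-free, $g\in\pi$. This proves the claim.

There are finitely many $G$-orbits of windows and finitely many permutations of $P(l)$. By the claim, there are finitely many $G_0$-orbits of windows. So $l$ projects to a finite subgraph of $T_G/G_0$. Its fundamental group is a finitely generated subgroup $G_1<G_0$ whose limit set contains both ends of $l$.

*Step 3: $G_1$ contains a reducible element.* We use an argument of Scott and Swarup [SS]. The Fuchsian group $G_1$ has no parabolics, because peripheral point-pushes are reducible. Its convex core $Y$ is therefore compact. By Scott's separability theorem [Sc], $Y$ embeds in a finite cover $\hat S$ of $S$.

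The simple geodesic determined by $l$ lifts to $Y$. The closure of this lift contains a minimal lamination $\hat\nu$, whose image is a compact minimal lamination $\nu\subset S$. The preimage of $\nu$ carries a transverse measure of full support, so its components are minimal, and $\hat\nu$ is one of them.

Take a small connected neighborhood $U$ of $\nu$. The component of its preimage containing $\hat\nu$ lies in a regular neighborhood of $Y$. The set $U$ contains an essential simple closed curve, and a nonzero power of this curve lifts to that component. This power is conjugate into $G_1$, and its point-push is reducible. This is a contradiction. ∎

### 2.3. Exponential growth

Dowdall [Do] related self-intersections of a pushing loop to stretching. We need the following multiplicative estimate.

**Lemma 2.2.** *Let $t_0,\dots,t_n$, with $n\ge2$, be a geodesic in $T$ with no simple subsegment of length $n_0$. Then*
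$$i(\alpha_{t_0},\alpha_{t_n})\ge2^{\lfloor (n-2)/n_0\rfloor}.$$

*Proof.* Let $c$ represent $\alpha_{t_0}$. Let $a$ represent some $\alpha_t$, in minimal position with $c$ in $S^z$. A *tip* for $a$ is an arc of $c\setminus a$ that cuts off a disc from the surface $S$ cut along $a$. By minimal position, every tip disc contains $z$. The tip discs are therefore nested.

If there is a tip, push $a$ across the largest tip disc, and then slightly off itself to the same side. The result $a'$ cobounds with $a$ an annulus containing $z$. The points of $c\cap a'$ correspond to the points of $c\cap a$ that are not endpoints of tips. We claim:

$(*)$ *Every tip disc $B'$ for $a'$ contains a tip disc for $a$ whose tip is a subarc of the tip of $B'$.*

The tip of $B'$ meets $a$. Otherwise it would extend across the annulus to a tip for $a$, whereas those tips miss $a'$. Since $a\cap a'=\emptyset$, the arcs of $a\cap B'$ have both ends on the tip of $B'$. An outermost one cuts off the required disc. This proves $(*)$.

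By $(*)$, every tip disc for $a'$ contains $z$. So $a'$ is again in minimal position with $c$ in $S^z$.

Iterate this operation, starting with $\alpha_{t_n}$. Intersection numbers strictly decrease, so we obtain an embedded path in $T$. The process ends when there is no bigon in $S$, that is, at a curve disjoint from $c$. The path therefore begins $t_n,t_{n-1},\dots,t_1$. Call the corresponding curves $a_n,\dots,a_1$.

Let $m_k$ be the number of tips for $a_k$, so $m_2\geq1$. A lifted tip disc for $a_k$ that contains $\tilde z$ has its base on the lift of $a_k$ labelled $e_k=[t_{k-1},t_k]$.

Let $\sigma$ be a tip for $a_k$, where $k+n_0\le n$. By $(*)$, there are nested tips
$$\sigma=\sigma_k\supset\sigma_{k+1}\supset\dots\supset\sigma_{k+n_0}$$
with nested discs. Suppose $\sigma$ contains only one tip for $a_{k+n_0}$. By $(*)$, it contains only one tip for each intermediate curve. The intersections of $a_{k+n_0}$ along $\sigma$ then correspond exactly to the endpoints of the $\sigma_j$.

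Lift the discs so that they contain $\tilde z$. A subarc of the lift of $\sigma$ now crosses exactly the lifts of $a_{k+n_0}$ labelled $e_{k+1},\dots,e_{k+n_0}$, in order. This segment is simple, contrary to hypothesis.

So every tip for $a_k$ contains at least two tips for $a_{k+n_0}$. Hence $m_{k+n_0}\ge2m_k$, and the lemma follows. ∎

Fix a vertex $t_0\in T_G$. Lemmas 2.1 and 2.2, together with (1), give
$$d_T(t_0,gt_0)\le C|g|+C\qquad(g\in G).$$
Thus $G$ is undistorted, and Theorem 1.1 proves Theorem A. ∎

## 3. Growth in the Kent–Leininger representation

### 3.1. Setup

Use orthonormal eigencoordinates for $L$, and call the first coordinate horizontal. Then
$$L=\mathrm{diag}(\lambda,\lambda^{-1}),\qquad\lambda=(3+\sqrt5)/2,$$
and the torus is $\mathbb T=\mathbb R^2/\Lambda$, where $\Lambda$ is a rotated copy of $\mathbb Z^2$. For the integer vector $(i,j)$, the product of the eigencoordinates is $\pm(i^2-ij-j^2)/\sqrt5$. Hence
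$$|w_1w_2|\ge1/\sqrt5\qquad(0\ne w\in\Lambda).\tag{2}$$

Let $X$ be the universal cover of $\mathbb R^2\setminus\Lambda$, and let $\hat X$ be its metric completion. This is a CAT(0) space. We call the added points *cusps*. We use the same letter for a point of $X$ and its images in $\mathbb R^2$ and $\mathbb T$. The group $\Gamma_8$ consists of all lifts to $X$ of the powers of $L$ on $\mathbb T\setminus\{0\}$.

For $x\in X$, put
$$S_x=\mathbb T\setminus\{0,x,Lx\}.$$
The three *marked points* are distinct because $L$ and $L-I$ are automorphisms of $\Lambda$. Since $X$ is simply connected, moving the marked points identifies all the $S_x$, up to isotopy, with one surface $S_{1,3}$.

If $g\in\Gamma_8$ covers $L^n$, the homeomorphism $L^n:S_x\to S_{gx}$ defines $\Delta(g)$. This is the representation of [KL]. It is injective, since forgetting $Lx$ gives the Birman embedding.

A geodesic between cusps of $\hat X$ is a finite concatenation of straight segments from cusp to cusp. By (2), none is horizontal or vertical. For a subpath $\gamma$ of such a geodesic, define the $\Gamma_8$-invariant quantity
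$$\|\gamma\|=\int_\gamma\sqrt{|dx_1\,dx_2|}.$$

**Theorem 3.1.** *Fix a cusp $p$. There is $C$ such that $\|[p,gp]\|\le C|\Delta(g)|+C$ for all $g\in\Gamma_8$.*

Throughout the proof, $c$ is a curve on $S_{1,3}$ whose class $\bar c\in H_1(\mathbb T)=\Lambda$ is nonzero. Its flat geodesic representative at $x$ is the projection of an axis in the completed universal cover of $S_x$. It is either a straight closed curve or a polygon with corners at marked points.

Let $h(x)$ be the total horizontal variation of this representative. Let $N_h(x)$ be the number of times its horizontal direction reverses. Define $v(x)$ and $N_v(x)$ using the vertical coordinate. Then $h\ge|\bar c_1|>0$ and $v\ge|\bar c_2|>0$.

The vertical leaves in the completed universal cover are convex, and their leaf space is the usual dual $\mathbb R$-tree. Both $h$ and $N_h$ can be read from the axis of $c$ in this tree. This has two consequences.

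1. They can be computed from any *taut* representative, meaning one whose lift maps locally injectively to the tree. A flat geodesic without vertical sides is taut.
2. They are constant along vertical segments in $X$, since vertical motion of the marked points extends to an isotopy preserving each vertical leaf.

The same statements hold for $v$ and $N_v$ with the directions exchanged.

### 3.2. The local picture at a cusp

The vertical rays from a cusp $q$ divide a neighborhood of $q$ into sectors, indexed consecutively by $k\in\mathbb Z$. Each sector contains one horizontal ray from $q$. At distance $r$ along this ray, $x\equiv((-1)^kr,0)\pmod\Lambda$.

Translate all three marked points by $-x$, which does not affect $h$ or $N_h$. A marked point $a$ then lies at $(r\xi_k(a),0)$, where
$$\xi_k(a)=(-1)^k\xi_0(a),\qquad \xi_0(a)\in\{-1,0,\lambda-1\}.$$
For $v$, translate by $-Lx$ instead. This gives the same three numbers multiplied by $\lambda^{-1}$, so the discussion below also applies to $v$, with different constants.

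Let $D=[-\delta,\delta]\times[-\eta,\eta]\subset\mathbb T$ be a small rectangle. For $x$ close to $q$, it contains the marked points, and the identifications between the $S_x$ can be supported in it. Put $c$ in minimal position with $\partial D$.

If $c$ misses $\partial D$, we call it *straight at $q$*. It is then represented near $q$ by a straight closed curve, so $h,v$ are constant and $N_h=N_v=0$ there.

Otherwise, the arcs of $c\setminus D$ are essential simple arcs in a one-holed torus. Each is parallel to a straight segment from $0$ to itself, with displacement $w\in\Lambda\setminus\{0\}$. Taking $D$ small and $\delta\ll\eta$, we may make these arcs straight, with endpoints on the vertical sides of $D$.

Call the components of $c\cap D$ *strands*. Each is a simple arc with marked points on both sides. A strand is a *through strand* if it joins the two vertical sides, and a *hairpin* otherwise. A hairpin *encloses* the points between itself and the side containing its ends.

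On the horizontal ray of sector $k$, pull each strand $\sigma$ tight relative to its endpoints. The resulting representative of $c$ is taut: each strand is geodesic without vertical sides, and the horizontal coordinate is strictly monotone outside $D$ and across $\partial D$.

Let $n_k(\sigma)$ be the number of interior horizontal extrema of the tightened strand. They occur at marked points. Its horizontal variation is $2\delta+r\mu_k(\sigma)$, where
$$\mu_k(\sigma)=2\sum_{\text{maxima}}\xi_k-2\sum_{\text{minima}}\xi_k.$$
The sequence of extrema does not depend on $r$, because changing $r$ is realized by an isotopy of $D$ that permutes its vertical segments. Thus, near $q$ on this ray,
$$h=\sum_w|w_1|+r\sum_\sigma\mu_k(\sigma),\qquad N_h=\sum_\sigma n_k(\sigma),\tag{3}$$
where the first sum runs over the arcs of $c\setminus D$.

**Lemma 3.2.** *For a strand $\sigma$ and $j\neq k$, put $J=\mu_j+\mu_k$.*

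1. *If $|j-k|=1$, then $J\ge|n_j-n_k|$.*
2. *If $|j-k|\ge2$, then $J\ge(1+n_j+n_k)/7$.*

*Proof.* By symmetry, assume that a hairpin has its ends on the left. The values of $\xi_k$ at consecutive extrema differ by at least $1$. A hairpin reaches at least as far right as any point it encloses. Pair maxima with adjacent minima, leaving out a rightmost maximum in the hairpin case. This gives
$$\begin{aligned}
\mu_k&\ge n_k&&\text{for a through strand},\\
\mu_k&\ge2\xi_k(a)+n_k-1&&\text{for a hairpin enclosing }a.
\end{aligned}\tag{4}$$

If $j-k$ is odd, then $\xi_j=-\xi_k$. So $J\ge n_j+n_k$ for a through strand, and $J\ge(n_j-1)+(n_k-1)$ for a hairpin. This proves part 1.

Since $|\xi_k|<2$, (4) always gives $J\ge n_j+n_k-10$. For part 2 it therefore suffices to prove $J\ge2$.

We may choose marked points $a,b$ on opposite sides of $\sigma$ and forget the third. This does not increase $\mu_j$ or $\mu_k$, because a tight strand minimizes horizontal variation in its homotopy class. The inequalities (4) still hold with two marked points.

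The vector from $a$ to $b$ is an invertible linear function of $x$. Passing to the next sector therefore changes the two-point picture by a half twist, always in the same direction. Distinct powers of this half twist give distinct classes, relative to endpoints, of an arc separating the two points.

*Through strands.* Exactly two separating classes have no extremum, and they differ by one half twist. Since $|j-k|\ge2$, the strand has at least two extrema in one of the sectors $j,k$. Hence $J\ge2$.

*Hairpins, $j-k$ odd.* Exactly three separating classes have a single extremum. One encloses the left point. The other two enclose the right point, passing above or below the left one. They are the images of the first under the half twist and its inverse. Since $|j-k|\ge3$, the strand has at least three extrema in one of the sectors $j,k$. Again $J\ge2$.

*Hairpins, $j-k$ even.* Now $\xi_j=\xi_k=:\xi$. Let $b$ be the rightmost of the original three points, so $\xi(b)\ge1$. If $\sigma$ encloses $b$, then (4) gives $J\ge4$. Otherwise keep $b$ and an enclosed point $a$. Only one class enclosing the left point has a single extremum. So in one of the two sectors there are at least three extrema, with maxima at $b$ and minima at $a$. Therefore
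$$J\ge2\xi(a)+\bigl(4\xi(b)-2\xi(a)\bigr)\ge4.\qquad∎$$

### 3.3. Convexity

A geodesic passing through a cusp makes an angle of at least $\pi$, so it enters and leaves through distinct sectors. We say it *turns* there if the sector indices differ by at least $2$, either for the sectors above or for those bounded by horizontal rays.

Along a subpath without turns, both $x_1$ and $x_2$ are monotone. At each cusp, such a subpath passes between opposite quadrants with exactly one quadrant in between. It can therefore be pushed off the cusps to a monotone path in $X$.

**Lemma 3.3.** *Let $\gamma$ be a geodesic between cusps, and let $c$ be straight at its initial cusp. Outside a finite set of exceptional points, which includes the cusps, $N_h,N_v$ are locally constant and*
$$dh=m_h\,|dx_1|,\qquad dv=m_v\,|dx_2|$$
*with $m_h,m_v$ locally constant. The functions $h,v$ extend continuously over the exceptional points. There are universal constants $C_1,\epsilon>0$ such that:*

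1. *$m_h,m_v$ are nonnegative and nondecreasing;*
2. *$N_h/C_1\le m_h\le C_1N_h$, and likewise for $v$;*
3. *at a turn where $c$ is not straight, $(1+m_h)(1+m_v)$ is multiplied by at least $1+\epsilon$.*

*Proof.* We treat $h$. Suppose first that $x\in\gamma$ is not on the vertical leaf of a cusp. The maps $L$ and $L-I$ preserve $\Lambda$ and the vertical direction, so no vertical segment joins marked points of $S_x$. The geodesic representative of $c$ therefore has no vertical side.

Count every marked point on this representative as a corner, and move the corners with the marked points. For nearby parameters the result is still taut, since at each corner a vertical ray lies strictly between the two sides. Its extrema remain at the same marked points. Thus $N_h$ is locally constant and $h$ is affine in $x_1$. If there are no corners, both are locally constant.

Now suppose $x$ is on the vertical leaf of a cusp $q$, possibly with $x=q$. The points of $\gamma$ just before and just after $x$ slide vertically onto the horizontal rays of two distinct sectors $j,k$ at $q$. If $c$ is straight at $q$, nothing changes at $x$. Otherwise, (3) shows that $h$ is affine on each side, with equal limits, and that
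$$m_h^+-m_h^-=\sum_\sigma(\mu_j+\mu_k).$$
Here $-$ and $+$ denote the values before and after $x$. Lemma 3.2 gives
$$m_h^+-m_h^-\ge|N_h^+-N_h^-|/7.\tag{5}$$
If $|j-k|\ge2$, it also gives
$$m_h^+-m_h^-\ge(1+N_h^-)/7.\tag{6}$$

The same description applies on one side at each endpoint of $\gamma$. By compactness there are only finitely many exceptional points.

Initially $m_h=N_h=0$. So (5) gives part 1 and $N_h\le7m_h$. Each extremum contributes a bounded amount to the slope, so $m_h\le CN_h$. This proves part 2. Part 3 follows from (6) and part 2. ∎

### 3.4. Shearing

The next lemma uses the fact that $x$ and $Lx$ move in different directions. It is in the spirit of Llibre and MacKay's theorem that non-collinear rotation vectors force entropy [LM].

Call $x\in X$ *thick* if it is at distance at least $1/10$ from every cusp. Put $\ell=h+v$.

**Lemma 3.4.** *There is a constant $C_0$, and for every $R$ a constant $A(R)$, both independent of $c$, with the following property. Suppose thick points $x,x'$ are joined by a monotone path in $X$ with displacement $d=(d_1,d_2)$, where $|d|\le R$. Then*
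$$|d_2|\,h(x)\le C_0\bigl(\ell(x)+\ell(x')\bigr)+A(R)N_h(x).$$
*The same holds with $d_1,v,N_v$ in place of $d_2,h,N_h$.*

*Proof.* The thick points form a compact set modulo deck transformations. Divide this set into finitely many small pieces. On each piece, choose a triangulation of $S_x$ by straight segments between marked points, of bounded length and constant isotopy type. A spanning tree of the dual graph gives a free basis of $\pi_1S_x$. Write $|u|_x$ for cyclically reduced word length in this basis.

We have
$$|c|_x\le C\ell(x).\tag{7}$$
Indeed, the marked points are a definite distance apart, so the flat geodesic has at most $C\ell(x)$ corners. Since $c$ is simple, it winds through an angle of at most $2\pi$ at each corner. A push-off therefore crosses the triangulation at most $C\ell(x)$ times.

For $B\in\{I,L\}$, join $0$ to $Bx$ by a path $\beta$ of at most two edges in the triangulation of $S_x$. Similarly join $0$ to $Bx'$ by a path $\beta'$ in $S_{x'}$. After transporting $\beta'$ back to $S_x$, the difference $\beta'-\beta$ is a cycle in $\mathbb T$ with class $-Bd+O(1)$.

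Let $u\in\pi_1S_x$ be any element, with image $\bar u\in\Lambda$. Its algebraic intersections with $\beta$ and $\beta'$ are bounded by $C|u|_x$ and $C|u|_{x'}$, respectively. Also $|\bar u|\le C|u|_x$. Hence
$$|\det(\bar u,Bd)|\le C(|u|_x+|u|_{x'}).$$
Since
$$\lambda\det(\bar u,d)-\det(\bar u,Ld)=(\lambda-\lambda^{-1})\bar u_1d_2,$$
we obtain
$$|\bar u_1d_2|\le C(|u|_x+|u|_{x'}),\tag{8}$$
with $C$ independent of $R$.

Put $N=N_h(x)$. If $N=0$, then $h(x)=|\bar c_1|$, and (7) and (8) finish the proof.

Suppose $N>0$. The lifted edges of the triangulation are convex. The flat geodesic of $c$ therefore passes, in order, through the closed triangles of its reduced dual edge path. Cut the cyclically reduced word of $c$ at triangles containing its $N$ extrema. This writes it without cancellation as $u^{(1)}\cdots u^{(N)}$, allowing empty words.

Each $\bar u^{(i)}$ is within bounded distance of the displacement between consecutive extrema. Thus
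$$\sum_i|\bar u^{(i)}_1|\ge h(x)-CN,\qquad\sum_i|u^{(i)}|_x\le|c|_x.$$

For fixed $R$, only finitely many changes of basis from $x$ to $x'$ occur, up to conjugation. This is because the homotopy class of a monotone path is determined by its endpoints and the side on which it passes each of boundedly many lattice points.

By the bounded cancellation lemma [Co], a fixed change of basis causes bounded cancellation at each junction of a reduced product. Applying this to high powers of $c$ gives
$$\sum_i|u^{(i)}|_{x'}\le|c|_{x'}+A'(R)N$$
for some constant $A'(R)$. Sum (8) over the $u^{(i)}$ and apply (7). ∎

### 3.5. Proof of Theorem 3.1

Fix a curve $c$ that is straight at $p$, and let $\gamma=[p,gp]$. By Lemma 3.3 and (2), the function
$$F=hv(1+m_h)(1+m_v)$$
is nondecreasing along $\gamma$ and is at least $1/\sqrt5$. All subpaths below have non-exceptional endpoints.

**Step 1.** *There are universal $K,\epsilon>0$ such that $F$ grows by a factor of at least $1+\epsilon$ along every subpath $\gamma'$ without turns and with $\|\gamma'\|\ge K$.*

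By Lemma 3.3(2), a nonzero slope is at least $1/C_1$. The claim therefore holds if one of $h,v,m_h,m_v$ more than doubles along $\gamma'$. Suppose none does.

Let $o$ be the initial point of $\gamma'$, and let $D_1,D_2$ be its absolute horizontal and vertical displacements. By monotonicity and Cauchy–Schwarz, $D_1D_2\ge K^2$.

Applying an element of $\Gamma_8$ to both $\gamma$ and $c$ multiplies $h,D_1$ by $\lambda^n$ and $v,D_2$ by $\lambda^{-n}$. It preserves the slopes and the numbers of extrema. We may thus assume $1/3\le D_1/D_2\le3$, so that $D_1,D_2\ge K/2$. By symmetry, assume $h(o)\ge v(o)$.

Set $R=8C_0+3$ and take $K\ge2R$. The path $\gamma'$ contains at least $D_2/(2R)$ non-overlapping subpaths of vertical displacement $R$. One of them has horizontal displacement at most $6R$. Shorten it by length at most $1$ at each end so that its endpoints $x,x'$ are thick and non-exceptional. Its displacement satisfies $|d_2|\ge R-2$ and $|d|\le7R$.

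We have $h(x)\ge h(o)$ and $\ell(x),\ell(x')\le4h(o)$. Lemma 3.4 gives
$$(R-2)h(o)\le8C_0h(o)+A(7R)N_h(x).$$
Since $N_h(x)\le C_1m_h(x)\le2C_1m_h(o)$, it follows that
$$h(o)\le2C_1A(7R)\,m_h(o).$$
On the other hand, $m_h$ is nondecreasing and $h$ at most doubles, so $m_h(o)D_1\le h(o)$. Therefore $D_1\le2C_1A(7R)$. This is impossible for large $K$.

**Step 2.** *The curve $c$ cannot be straight at two consecutive turns.*

The path between consecutive turns is monotone, so its displacement $d\in\Lambda$ is nonzero. Suppose $c$ is straight at both. For $B\in\{I,L\}$, take arcs joining $0$ to $Bx$ inside the small rectangles at the two cusps. Both miss $c$. After transport, their difference is a cycle of class $\pm Bd$. Hence
$$\det(\bar c,d)=\det(\bar c,Ld)=0.$$
By (2), $d$ and $Ld$ are linearly independent. This contradicts $\bar c\ne0$.

**Step 3.** Every subpath $\gamma'$ with $\|\gamma'\|\ge2K+1$ contains either two consecutive turns or a subpath to which Step 1 applies. By Step 2 and Lemma 3.3(3), $F$ grows by a definite factor in either case. Its limiting value at the end of $\gamma$ therefore satisfies
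$$\log F_{\rm end}\ge\|\gamma\|/C-C.\tag{9}$$

If $c$ is straight at $gp$, then $F_{\rm end}=|\bar c_1\bar c_2|$, and we are done. Otherwise let $s$ be the number of strands at $gp$. The incoming slope is $m_h=-\sum_\sigma\mu_j(\sigma)$, which is at most $4s$ by (4). The same bound holds for $m_v$. By (3),
$$F_{\rm end}\le(1+4s)^2\Bigl(\sum_w|w_1|\Bigr)\Bigl(\sum_w|w_2|\Bigr).$$

The right side is unchanged on replacing $(gp,c)$ by $(p,\Delta(g)^{-1}c)$. At the fixed cusp $p$, both $s$ and $\sum|w|$ are at most a constant times the length of the curve in a fixed hyperbolic metric. By (1),
$$\log F_{\rm end}\le C|\Delta(g)|+C.$$
Together with (9), this proves the theorem. ∎

## 4. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Let $Q<\Gamma_8$ be nontrivial and finitely generated, with $\Delta(Q)$ purely pseudo-Anosov. By the theorem of Kent and Leininger, $Q$ has no parabolics.

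By tameness [Ag, CG] and the covering theorem [Ca], a finitely generated subgroup of a finite-volume hyperbolic $3$-manifold group is geometrically finite or is a virtual fiber group. Virtual fiber groups in $\Gamma_8$ contain parabolics. Hence $Q$ acts cocompactly on the convex hull $\mathcal H\subset\mathbb H^3$ of its limit set. Let $\rho:\mathbb H^3\to\mathcal H$ be nearest-point projection.

The cusps $q$ of $\hat X$ correspond equivariantly to the parabolic fixed points of $\Gamma_8$. Choose an invariant family of disjoint horoballs $B_q$.

The sets $\rho(B_q)$ have uniformly bounded diameter. For horoballs at distance at least $1$ from $\mathcal H$, this is the standard bounded projection property of convex sets. The remaining horoballs form finitely many $Q$-orbits. None is centered in the limit set of $Q$, because $\mathcal H$ has compact image in $\mathbb H^3/\Gamma_8$. So each has bounded projection.

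Consider a straight segment between cusps, with displacement $w$. Some $\Gamma_8$-translate of it has Euclidean length at most $C\sqrt{|w_1w_2|}$. By (2), the endpoints of this translate are joined by at most $C\sqrt{|w_1w_2|}$ edges of the lifted square tiling of $\hat X$. These edges form finitely many orbits, so the horoballs at the two ends of an edge are a bounded distance apart.

It follows that $B_p$ and $gB_p$ are joined by a chain of at most $C\|[p,gp]\|+1$ horoballs, with consecutive ones a bounded distance apart. For $g\in Q$, project this chain to $\mathcal H$. Since $Q$ acts geometrically there, its word length satisfies
$$|g|_Q\le C\|[p,gp]\|+C.$$
By Theorem 3.1, $\Delta(Q)$ is undistorted. Theorem 1.1 completes the proof. ∎

*Proof of Corollary C.* The group $\Gamma_8$ contains cocompact Fuchsian subgroups (see [KL, §1]). Let $Q$ be one. It has no parabolics, so $\Delta(Q)$ is convex cocompact by Theorem B.

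To pass to closed surfaces, we use branched covers, as in [KL]. Given a genus $n\ge4$, choose $k\in\{3,4,5\}$ and an integer $d$ with $2n-2=3d-k$. Choose three partitions of $d$ with $k$ parts in total, each part at least $2$. This is possible because $d=k=3$ when $n=4$, and $d\ge4$ otherwise.

Over a torus, all branch data satisfying the Riemann–Hurwitz condition are realized by a connected cover [EKS]. We obtain a cover $S_n\to\mathbb T$ with $S_n$ closed of genus $n$, branched over the three marked points and ramified at every preimage.

A finite-index subgroup $Q'$ of $\Delta(Q)$ lifts, giving a homomorphism $Q'\to\mathrm{Mod}(S_n)$. Quadratic differentials with at most simple poles at the marked points lift to holomorphic ones. The induced equivariant map of Teichmüller spaces is therefore an isometric embedding with convex image.

Thus the torsion-free group $Q'$ acts properly, with quasiconvex orbits, on the Teichmüller space of $S_n$. It embeds as a convex cocompact closed surface subgroup of $\mathrm{Mod}(S_n)$.

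Finally, the extension of a convex cocompact subgroup of $\mathrm{Mod}(S_n)$ by $\pi_1S_n$ is word hyperbolic [Ha, MS]. Here that extension is the fundamental group of the surface bundle with monodromy $Q'$. ∎

## References

[Ag] I. Agol, *Tameness of hyperbolic 3-manifolds*, arXiv:math/0405568.

[BBKL] M. Bestvina, K. Bromberg, A. Kent, C. Leininger, *Undistorted purely pseudo-Anosov groups*, J. Reine Angew. Math. 760 (2020).

[Ca] R. Canary, *A covering theorem for hyperbolic 3-manifolds and its applications*, Topology 35 (1996).

[CG] D. Calegari, D. Gabai, *Shrinkwrapping and the taming of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 19 (2006).

[Co] D. Cooper, *Automorphisms of free groups have finitely generated fixed point sets*, J. Algebra 111 (1987).

[DDLRS] S. Dowdall, M. Durham, C. Leininger, J. Russell, A. Sisto, *Hierarchically hyperbolic surface-by-surface groups*, arXiv:2609.40240 (2026).

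[DKL] S. Dowdall, A. Kent, C. Leininger, *Pseudo-Anosov subgroups of fibered 3-manifold groups*, Groups Geom. Dyn. 8 (2014).

[Do] S. Dowdall, *Dilatation versus self-intersection number for point-pushing pseudo-Anosov homeomorphisms*, J. Topol. 4 (2011).

[EKS] A. Edmonds, R. Kulkarni, R. Stong, *Realizability of branched coverings of surfaces*, Trans. Amer. Math. Soc. 282 (1984).

[FM] B. Farb, L. Mosher, *Convex cocompact subgroups of mapping class groups*, Geom. Topol. 6 (2002).

[Ha] U. Hamenstädt, *Word hyperbolic extensions of surface groups*, arXiv:math/0505244.

[Iv] N. Ivanov, *Subgroups of Teichmüller modular groups*, Transl. Math. Monogr. 115, AMS, 1992.

[KL] A. Kent, C. Leininger, *Atoroidal surface bundles*, Ann. of Math.; arXiv:2405.12067.

[KLS] A. Kent, C. Leininger, S. Schleimer, *Trees and mapping class groups*, J. Reine Angew. Math. 637 (2009).

[LM] J. Llibre, R. MacKay, *Rotation vectors and entropy for homeomorphisms of the torus isotopic to the identity*, Ergodic Theory Dynam. Systems 11 (1991).

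[LR] C. Leininger, J. Russell, *Pseudo-Anosov subgroups of general fibered 3-manifold groups*, Trans. Amer. Math. Soc. Ser. B 10 (2023).

[MS] M. Mj, P. Sardar, *A combination theorem for metric bundles*, Geom. Funct. Anal. 22 (2012).

[Ry] J. Ryang, *Pseudo-Anosov subgroups of surface bundles over tori*, arXiv:2505.07848.

[Sc] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978).

[SS] P. Scott, G. Swarup, *Geometric finiteness of certain Kleinian groups*, Proc. Amer. Math. Soc. 109 (1990).
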